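\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Pair Correlation of $\alpha a_n^{\theta}$ for Arbitrary $a_n$ and Random $\theta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $\alpha\ne0$ and any increasing sequence $(a_n)$ of positive integers. We prove that $\{\alpha a_n^\theta\}$ has Poissonian pair correlation for almost all $\theta>2$, and that the threshold $2$ is optimal. If $a_n\le n^{1+o(1)}$, as for the primes, the range extends to $(0,\frac13)\cup(1,\infty)$. For the squarefree numbers and the integers it extends to $(0,\infty)$. This improves a theorem of Shubin, who treated $a_n=n$ and $\theta\in(0,\frac35)\cup(3,\infty)$.

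We estimate the first absolute moment of the error in place of the variance. The main tool is decoupling for the moment curve.
\end{abstract}

\maketitle

\section{Introduction}

A real sequence $(x_n)$ has \emph{Poissonian pair correlation} (PPC) if, for each $s>0$,
\[
\frac1N\#\Big\{1\le m\ne n\le N:\|x_m-x_n\|\le\frac sN\Big\}\to2s\qquad(N\to\infty).
\]
For $x_n=\alpha n^\theta$ this property was first studied by Rudnick and Sarnak~\cite{RS}. It is expected to hold for all $\alpha\ne0$ and all positive non-integer $\theta\ne\frac12$. It has been proved for $\theta<\frac{14}{41}$ by Lutsko, Sourmelidis and Technau~\cite{LST}, for $\theta<\frac{43}{117}$ by Radziwi\l\l\ and Shubin~\cite{RSh}, and for $\theta<\frac{77}{208}$ by Wang~\cite{Wang}.

More is known when $\alpha$ is random. For each positive $\theta\neq1$, the sequence $(\alpha n^\theta)$ has PPC for almost all $\alpha$ \cite{RS,AEBM,RT}. For dilates $(\alpha a_n)$ of a general integer sequence, the answer depends on the additive structure of $(a_n)$~\cite{ALL}. It is negative for the primes~\cite{Wal}.

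Here $\alpha$ is fixed and the exponent is random. Technau and Yesha~\cite{TY} proved PPC of $(\alpha n^\theta)$ for almost all $\theta>7$. Shubin~\cite{Sh} extended this to $(0,\frac35)\cup(3,\infty)$, and observed that both endpoints appear to be the limit of his method. For certain rapidly growing $a_n$, the sequences $(a_n^\theta)$ were treated in~\cite{AB,ABTY}.

We consider an arbitrary real sequence with
\begin{equation}\label{sep}
a_1\ge1,\qquad a_{n+1}-a_n\ge1 .
\end{equation}
By Koksma's theorem~\cite{Kok}, $(\alpha a_n^\theta)$ is then uniformly distributed for almost all $\theta>1$. Our main result gives the exact range in which the analogue for pair correlation holds.

\begin{theorem}\label{thmA}
Let $\alpha\ne0$ and let $(a_n)$ satisfy \eqref{sep}. Then $(\alpha a_n^\theta)$ has PPC for Lebesgue-almost all $\theta>2$.

On the other hand, there is an increasing sequence of positive integers $(a_n)$ for which $(\alpha a_n^\theta)$ fails to have PPC for every $\alpha$ and every $0<\theta<2$.
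\end{theorem}

The counterexample has very long gaps. For dense sequences we can go further.

\begin{theorem}\label{thmB}
Let $\alpha\ne0$ and let $(a_n)$ satisfy \eqref{sep} and $a_n\le n^{1+o(1)}$. Then $(\alpha a_n^\theta)$ has PPC for almost all $\theta\in(0,\frac13)\cup(1,\infty)$.
\end{theorem}

This applies to the primes, to sums of two squares, and to every set of positive lower density. Call a set of positive integers \emph{rational} if, for every $\delta>0$, it differs from some periodic set by a set of upper density less than $\delta$. The squarefree numbers are an example.

\begin{theorem}\label{thmC}
Let $\alpha\ne0$ and let $a_1<a_2<\cdots$ enumerate a rational set of positive density. Then $(\alpha a_n^\theta)$ has PPC for almost all $\theta>0$.
\end{theorem}

The case $a_n=n$ contains Shubin's theorem. We expect Theorem~\ref{thmB} to hold on $[\frac13,1]$ too, but we cannot prove this, even for the primes.

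The papers \cite{TY,Sh} bound the variance by estimating oscillatory integrals one at a time. We work in $L^1$, where rare bad configurations may be discarded, and control these configurations with the decoupling theorem of Bourgain, Demeter and Guth~\cite{BDG}. This use of decoupling is modelled on the theory of restricted projections, in particular on the work of Gan, Guo and Wang~\cite{GGW}. For $\theta<\frac13$ we adapt the differencing argument used for bilinear averages along curves \cite{Bou,Li}.

\subsection*{Plan of the paper}
Section~2 contains a first reduction and an outline. Section~3 states the tools. Sections~4, 5 and~6 treat $\theta>1$, $\theta>2$ and $\theta<1$, respectively. The two main technical propositions are proved in Sections~7 and~8.

\subsection*{Notation}
Put $e(x)=e^{2\pi ix}$ and $\T=\R/\Z$, and let $\|x\|$ be the distance from $x$ to $\Z$. For an interval $J$, we write $\E_J$ for the mean over $J$, $\|\cdot\|_J$ for the supremum norm, and $\theta_J$ for the left endpoint. The norm $\|\cdot\|_1$ is taken on $\T$. The \emph{spectrum} of a function is the support of its Fourier transform.

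A small number $\eps>0$ is chosen after all other constants. The relation $X\lesssim Y$ means $X\ll N^{C\eps}Y$ with $C$ independent of $\eps$. A quantity is \emph{negligible} if it is $O(N^{-A})$ for every $A$.

A \emph{$K$-kernel} is a function $\Psi(x)=\sum_k\beta(k/K)e(kx)$, where $\beta$ is supported in $[\frac12,2]$ and $\beta^{(r)}\ll_r1$. Both $|\Psi(x)|$ and $|\Psi'(x)|/K$ are then $\ll K(1+K\|x\|)^{-2}$.

\section{Proof outline}

\subsection*{Reduction to a first moment}
We may assume $\alpha>0$. Fix a compact interval $\Theta=[\theta_A,\theta_B]$ in the relevant range, and an even non-negative $f\in C_c^\infty(\R)$ with $\int f=1$. Put
\[
\Phi(x)=N\sum_{j\in\Z}f(N(x+j))=\sum_{k\in\Z}\widehat f(k/N)e(kx).
\]
Up to a negligible error, $\Phi-1=2\operatorname{Re}\sum_K\Phi_K$, where $K\le N^{1+\eps}$ is dyadic and $\Phi_K$ is a $K$-kernel. For a pair $P=(a,b)$ of elements $a>b$ of $\{a_1,\dots,a_N\}$, write
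\[
\phi_P(\theta)=\alpha(a^\theta-b^\theta).
\]
It suffices to prove that, for some $\eta>0$,
\begin{equation}\label{goal}
\int_\Theta\Big|\sum_P\big(\Phi(\phi_P(\theta))-1\big)\Big|\,d\theta\ll N^{2-\eta}.
\end{equation}
Indeed, Markov's inequality and the Borel--Cantelli lemma then give almost sure convergence along $N_i=i^A$, for any integer $A>1/\eta$. Our $\eta$ does not depend on $f$, and countably many $f$ suffice to approximate intervals. Since $N_{i+1}/N_i\to1$, monotonicity extends the convergence to all $N$.

Suppose that $a\le N^{O(1)}$ and $\theta_A>1$, or that $a\le N^{1+\eps}$. Then $N\phi_P\to\infty$, so $\Phi(\phi_P)=0$ unless $\phi_P\ge\frac12$. As $\phi_P'\ge\phi_P/\theta$, we get
\begin{equation}\label{first}
\int_\Theta\Phi(\phi_P)\,d\theta\ll\int_{1/2}^{N^{O(1)}}\Phi(z)\frac{dz}z\ll\log N .
\end{equation}
Call $P$ \emph{admissible} if $b\ge N^{1-\eps}$ and $a-b\ge N^{1-\eps}$. Only $O(N^{2-\eps})$ pairs are inadmissible. They may be omitted from \eqref{goal} whenever \eqref{first} applies.

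\subsection*{Large $\theta$}
The rest of this section is informal. Regard $\phi_P(\theta)$ modulo $1$ as the position of a particle at time $\theta$. There are about $N^2$ particles, and we count those within $1/N$ of the origin. If $\theta>1$, each particle moves uniformly, to within $1/N$, for several turns. One turn is described by a position and a relative speed, each to precision $1/N$. So there are $N^2$ possible states.

Decoupling shows that the count is usually correct when there are many more particles than states. In our problem the two numbers agree, and any further power saving is enough.

If the speeds are spread out on a slightly finer scale, decoupling also shows that the particles are well spaced in position and speed. A fourth moment estimate then supplies the saving. This always happens for dense sequences. Otherwise the particles form large clusters which rotate almost rigidly, and we show that different clusters are uncorrelated. This step uses $\theta>2$.

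\subsection*{Small $\theta$}
If $a$ runs over a residue class, we solve $\alpha(a^\theta-b^\theta)=j$ for $a$ and take the pairs $(b,j)$ as particles. There are now $N^{1+\theta}$ particles and $N^{2\theta}$ states, so decoupling suffices for $\theta<1$. For general dense sequences we use instead the invariance of $(a^\theta,b^\theta)$ under $(a,b,\theta)\mapsto(a^t,b^t,\theta/t)$.

\section{Auxiliary lemmas}

\begin{lemma}\label{sign}
Let $\omega$ be a step function supported in $[1,X]$, where $X\ge3$. Suppose that $\omega(x)(x-x_0)$ does not change sign, for some $x_0\in[1,X]$. Put $E(\theta)=\alpha\theta\int\omega(x)x^{\theta-1}dx$. Then, on $\Theta$,
\[
\int|\omega(x)|\Big|\log\frac x{x_0}\Big|x^{\theta-1}dx\ll|E'|\log X+|E''|,\qquad E'''\ll(\log X)^2(|E'|+|E''|).
\]
\end{lemma}

\begin{proof}
With $L=\log x$ we have $E^{(r)}=\int\omega w_r$, where $w_r=\alpha x^{\theta-1}(\theta L^r+rL^{r-1})$. The ratios $\lambda_r=w_r/w_1$ satisfy $1\le d\lambda_2/dL\le2$ and $d\lambda_3/dL\ll\log X$. Now
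\[
E^{(r)}-\lambda_r(x_0)E'=\int\omega\,(\lambda_r-\lambda_r(x_0))\,w_1 .
\]
For $r=2$ the integrand has constant sign, which gives the first bound. The integrand for $r=3$ is $O(\log X)$ times that for $r=2$, which gives the second.
\end{proof}

Note that $E=\phi_P$ when $\omega$ is the indicator of $[b,a]$. The next lemma is the decoupling theorem of \cite{BDG}; see \cite{GLYZ} for its formulation with parallelepipeds.

\begin{lemma}\label{BDG}
Let $d\ge2$ and $p=d(d+1)$. Divide $[0,1]$ into intervals $I=[t_I,t_I+\delta]$. Suppose that each $F_I\in L^p(\R^d)$ has spectrum in the set where
\[
\Big|(-t_I)^r+\sum_{i=1}^r\binom ri(-t_I)^{r-i}\xi_i\Big|\le C\delta^r\qquad(1\le r\le d).
\]
Then $\|\sum_IF_I\|_p\ll_{C,d,\eps}\delta^{-\eps}(\sum_I\|F_I\|_p^2)^{1/2}$.
\end{lemma}

For the next two statements, fix $c,C>0$ and an interval $J$ with $N^{-C}\le|J|\le N^{-c}$. Let $(\phi_P)_{P\in\cP}$ be \emph{any} family of at most $N^C$ real functions with $\|\phi_P^{(r)}\|_J\ll_rN^C(\log N)^r$ for all $r$. For $1\le K\le N^C$ put
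\[
\nu(K)=\max_P\#\big\{P'\in\cP:\|\phi_P'-\phi_{P'}'\|_J\le(K|J|)^{-1}\big\}.
\]
Let $\mathcal K\subset[K/2,2K]$ be an interval of length $O(K')$, where $1\le K'\le K$.

\begin{proposition}\label{dec}
There is $p=p(c,C)\ge6$ with the following property. Divide $J$ into intervals $I$ of equal length $\ell\ge N^{-3C}$. Let $A:J\times\T\times\R\to\mathbb C$ be measurable with $A\ll N^C$, and let each $A(\theta,\cdot,\cdot)$ have spectrum in $\mathcal K\times[-K\ell,K\ell]$. Suppose that, for every $I$,
\begin{enumerate}
\item[(i)] the functions $\phi_P'$ are covered by $Z$ balls of radius $(K\ell)^{-1}$ for the norm $\|\cdot\|_I$;
\item[(ii)] $\int_\T|\E_IA(\theta,\phi(\theta)+y,\phi'(\theta))|^pdy\le B_I$ whenever $\|\phi'-\phi_P'\|_I\le N^\eps(K\ell)^{-1}$ for some $P$.
\end{enumerate}
Let $B$ be the mean of the $B_I$. Then
\[
\sum_{P}\big|\E_JA(\theta,\phi_P(\theta),\phi_P'(\theta))\big|\lesssim|\cP|^{1-1/p}\big(\nu(K)K'ZB\big)^{1/p}+N^{-1}.
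\]
\end{proposition}

\begin{corollary}\label{cor}
\textup{(a)} If $\Psi$ has spectrum in $\mathcal K$ and $\|\Psi\|_1\ll1$, then
\[
\E_J\Big\|\sum_P\Psi(\phi_P(\theta)+\cdot)\Big\|_1\lesssim|\cP|^{1-1/p}(\nu(K)K')^{1/p}.
\]
\textup{(b)} Suppose that $|\phi_P'|\asymp Q$ and $\phi_P''\ll Q\log N$ on $J$, where $Q\ge\max(KN^c,|J|^{-1})$. Suppose also that $|\phi_P'-\phi_{P'}'|\le V$ on $J$ for all $P,P'$. Then, for any $K$-kernel $\Psi$ and any measurable $g$ with $|g|\le1$,
\[
\Big|\E_J\,g\sum_P\Psi(\phi_P)\Big|\lesssim|\cP|^{1-1/p}\Big(\nu(K)K\Big(1+\frac{KV}Q\Big)\E_J|g|\Big)^{1/p}+N^{-1}.
\]
\end{corollary}

\begin{proof}
For (a), use duality and take $A(\theta,x)=\int g(\theta,y)\Psi(x+y)dy$ with $|g|\le1$. For $\ell\asymp N^{-3C}$ we have $Z=1$ and $B_I\ll1$.

For (b), take $A(\theta,x)=g(\theta)\Psi(x)$ and $\ell\asymp1/Q$. Each $\phi_P'$ varies by $O(\log N)$ on $I$, so $Z\ll1+KV/Q$. If $K\ge N^{2\eps}$, the functions in (ii) have $|\phi'|\asymp Q$, whence $\E_I|\Psi(\phi+y)|\ll1$. For smaller $K$ this mean is trivially $\lesssim1$. Since $\int|\E_I\,g\Psi(\phi+y)|dy\ll\E_I|g|$, we may take $B_I\lesssim\E_I|g|$.
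\end{proof}

The second proposition concerns particles in uniform motion. The trivial bound for its left side is $\mu K^2$.

\begin{proposition}\label{lin}
There is an absolute $c_0\in(0,1)$ with the following property. Fix $\gamma>0$. Let $K^{\gamma}\le U\le K^{1/10}$ and $T=U^{3/2}$, and let $\Psi$ be a $K$-kernel. Let $(x_P,v_P)$ be points of $\T\times[1,3]$, at most $\mu$ of which lie in any rectangle of size $\frac UK\times\frac1{KU}$. Then
\[
\frac1T\int_0^T\Big|\sum_P\Psi(x_P+v_Pt)\Big|\,dt\ll\mu K^2U^{-c_0}.
\]
\end{proposition}

\section{Proof for $\theta>1$}

In this section we prove Theorem~\ref{thmB} for $\theta>1$. Most of the argument is also needed for Theorem~\ref{thmA}, so we treat two settings together.

\subsection*{Setup}
Choose $0<c\le\frac1{100}$ so that the condition on $\theta_A$ below holds, and put
\[
U=\lfloor N^c\rfloor,\qquad\Lambda=U^{c_0/5}.
\]
Divide $\Theta$ into equal intervals $J$ as follows.
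\begin{itemize}
\item \emph{Dense setting:} $\theta_A\ge1+10c$, all $a\le N^{1+\eps}$, and $\frac12N^{-c}\le|J|\le N^{-c}$.
\item \emph{General setting:} $\theta_A\ge2+10c$, all $a\le N^{C_0}$ for a fixed $C_0$, and $|J|\asymp(NU\log^2N)^{-1}$.
\end{itemize}
Fix $J$. Split the admissible pairs into $O(\log N)$ classes according to $\phi_P'(\theta_J)\in[Q,2Q)$, and fix one class. Then $Q\ge N^{1+9c}$ in the dense setting and $Q\ge N^{2+9c}$ in the general one. Since $0\le\phi_P''\ll\phi_P'\log N$, we have $Q\le\phi_P'\le3Q$ on $J$. For intervals $I$ within $O(|J|)$ of $J$, a change of variable gives
\begin{equation}\label{turn}
\int_I|\Psi(\phi_P)|\,d\theta\ll(|I|+Q^{-1})\|\Psi\|_1 .
\end{equation}

Let $P=(a,b)$ and $P'=(a',b')$ be distinct, with $a\ge a'$, and put $E=\phi_P-\phi_{P'}$. Lemma~\ref{sign} applies with $x_0=b$. If $a>a'$, the integral in that lemma is $\gg a^{\theta-2}(a-b)\min(a-a',a-b)$. If $a=a'$, then directly
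\begin{equation}\label{samea}
|E'|\gtrsim N^{\theta-1}|b-b'|.
\end{equation}
In both settings we obtain
\begin{equation}\label{rep}
|E'|+|E''|\gtrsim N^{\theta-1}\min(1+|a-a'|,N).
\end{equation}
By the bound for $E'''$ and Gronwall's inequality, $|E'|+|E''|$ changes by at most a bounded factor on $J$. Taylor's formula then gives, for intervals $I\subset J$,
\begin{equation}\label{jet}
\|E'\|_I\asymp|E'(\theta_I)|+|I||E''(\theta_I)|.
\end{equation}

These bounds show that $\nu(K)=1$ in the dense setting. In the general setting, a pair counted by $\nu(K)$ has $|a-a'|\lesssim N^{1-8c}/K$, and by \eqref{samea} each $a'$ occurs at most once. Thus, in both settings,
\begin{equation}\label{nu}
\nu(K)\ll1+N^{1-7c}/K .
\end{equation}

\subsection*{Well-spread speeds}
Put $v_0=Q/(NU)$.

\begin{proposition}\label{light}
In either setting, let $\cP$ be a subset of our class such that
\begin{equation}\label{spread}
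\E_J\#\{(P,P')\in\cP^2:|\phi_P'-\phi_{P'}'|\le v_0\}\lesssim\Lambda N^3/U.
\end{equation}
Then $\E_J|\sum_{P\in\cP}(\Phi(\phi_P)-1)|\lesssim N^2\Lambda^{-1/p}$.
\end{proposition}

\begin{proof}
It suffices to treat each $\Phi_K$. For $K\le N/\Lambda$, apply Corollary~\ref{cor}(b) with $V\ll Q$, noting that $\nu(K)K^2\ll N^2/\Lambda$. Larger $K$ take three steps.

\smallskip
\textit{Step 1. Equidistribution among pairs of equal speed.}
Let $\psi\ge0$ be a Schwartz function with spectrum in $[-1,1]$ and $\psi\ge1$ on $[0,1]$. Let $\mathcal F$ be the Fej\'er kernel of order $K_0=\lfloor N/(U\Lambda)\rfloor$. For $j\in\Z$ put
\[
M_j(\theta)=\sum_P\psi\Big(\frac{\phi_P'}{v_0}-j\Big),\qquad
D_j(\theta,y)=\sum_P\psi\Big(\frac{\phi_P'}{v_0}-j\Big)\mathcal F(\phi_P-y).
\]
We claim that
\begin{equation}\label{equi}
\E_J\sum_j\|D_j-M_j\|_1\lesssim N^2\Lambda^{-1/p}.
\end{equation}
Split $\mathcal F-1$ smoothly into dyadic pieces $\Psi$ and their conjugates, where $\Psi$ has frequencies of size $K_1\ll K_0$ and $\|\Psi\|_1\ll1$. By duality we must apply Proposition~\ref{dec} to
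\[
A(\theta,x,v)=\sum_j\psi(v/v_0-j)\int g_j(\theta,y)\Psi(x-y)\,dy,\qquad|g_j|\le1 .
\]
Choose $\ell$ between $(K_1v_0)^{-1}$ and $2(K_1v_0)^{-1}$; this is less than $|J|$. The spectral condition holds and $B_I\ll1$. Sorting the pairs by $\phi_P'(\theta_I)$ and $\phi_P''(\theta_I)$ and using \eqref{jet}, we find
\[
Z\lesssim\frac Q{v_0}\Big(1+\frac{\ell Q}{v_0}\Big)\ll NU\Big(1+\frac{N^2U^2}{K_1Q}\Big).
\]
In the dense setting $\nu=1$, and in the general setting the last bracket is bounded. In both cases $\nu(K_1)K_1Z\lesssim NU(K_1+N^{1-7c})\ll N^2/\Lambda$. This proves \eqref{equi}.

\smallskip
\textit{Step 2. Removal of crowded boxes.}
For each $\theta$, place the points $(\phi_P,\phi_P')$ in boxes, each the product of an arc of length $1/(10K_0)$ and an interval $[jv_0,(j+1)v_0)$. If a box contains $n$ points, then $D_j\gg K_0n$ on its arc. If moreover $n\ge C_1M_j/K_0$ for a large constant $C_1$, the integral of $D_j-M_j$ over the arc is $\gg n$. Remove the points in all such boxes. By \eqref{equi}, their mean number is $\lesssim N^2\Lambda^{-1/p}$.

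Let $n_j$ count the pairs with $\phi_P'\in[jv_0,(j+1)v_0)$. Then $\sum_jn_jM_j\ll\sum_jn_j^2$, whose mean is bounded by \eqref{spread}. So we may also remove the points with $M_j>\Lambda^2N/U$, at a mean cost $\lesssim N^2/\Lambda$. Every box now contains $O(\Lambda^3)$ points.

\smallskip
\textit{Step 3. Linearization.}
Let $N/\Lambda<K\le N^{1+\eps}$ and $T=U^{3/2}$. Replace $\theta$ by $\theta+t/Q$ and average over $0\le t\le T$. We have
\[
\phi_P(\theta+t/Q)=x_P+v_Pt+O(N^{-1-5c}),\qquad x_P=\phi_P(\theta),\quad v_P=\phi_P'(\theta)/Q .
\]
By \eqref{turn} and the bound for $\Phi_K'$,
\[
\E_J\Big|\sum_P\Phi_K(\phi_P)\Big|=\E_J\frac1T\int_0^T\Big|\sum_P\Phi_K(x_P+v_Pt)\Big|dt+O(N^{2-c}).
\]
Each removed point contributes $O(1)$ to the average over $t$. The remaining points satisfy the hypothesis of Proposition~\ref{lin} with $\mu\ll\Lambda^4$. They contribute $\lesssim\Lambda^4N^2U^{-c_0}=N^2/\Lambda$.
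\end{proof}

\subsection*{Dense sequences}
We check \eqref{spread} for the whole class in the dense setting, where $Q=N^{\theta+O(\eps)}$ on $J$. Let $P'\ne P$ and $r=1+|a-a'|$. By \eqref{rep}, $|E''|\gtrsim Qr/N$ wherever $|E'|\le v_0$. The set of such $\theta\in J$ consists of $O(1)$ intervals, so its measure is $\lesssim1/(Ur)$.

This set is empty unless $|E'(\theta_J)|\lesssim Q|J|$. By \eqref{samea}, that leaves $\lesssim N|J|$ values of $b'$ for given $P$ and $a'$. Hence the left side of \eqref{spread} is
\[
\lesssim\sum_P\Big(1+\sum_{a'}\frac N{U(1+|a-a'|)}\Big)\lesssim\frac{N^3}U .
\]
Summing Proposition~\ref{light} over the classes and over $J$ gives \eqref{goal}. This proves Theorem~\ref{thmB} for $\theta>1$.

\section{Proof for $\theta>2$}

We now prove Theorem~\ref{thmA}. Put $C_0=100/(\theta_A-2)$.

\subsection*{Pairs with $a>N^{C_0}$}
Here a variance bound suffices. Up to a negligible error, the mean square of the sum over these pairs is
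\[
\ll\sum_{P,P'}\ \sum_{0<|k|,|k'|\le N^{1+\eps}}\Big|\int_\Theta e(E)\,d\theta\Big|,\qquad E=k\phi_P-k'\phi_{P'}.
\]
The terms with $a=a'$ and $k=k'$ contribute $\lesssim N^3$ by the first derivative test. We set them aside.

Call $E$ \emph{small} if $\max_{1\le r\le4}|E^{(r)}(\theta_0)|\le N^{40}$ for some $\theta_0\in\Theta$. If $E$ is not small, van der Corput's lemma bounds the integral by $O(N^{-10})$, because each derivative of $E$ has $O(1)$ zeros (see \cite{TY}). It remains to count the small $E$.

The step function $\omega$ of $E$ is a non-zero integer on the unit interval ending at $X=\max(a,a')$. If $\omega$ changes sign at most once, Lemma~\ref{sign} gives $|E'|\log X+|E''|\gg X^{\theta-2}$, and $E$ is not small. So for small $E$ the two intervals are strictly nested, say $b<b'<a'<a$.

Apply the three operators $\partial_\theta-\log x$, for $x\in\{b,b',a'\}$, to $E'$ at $\theta_0$. This gives $a^{\theta_0-2}\log(a/b)\ll N^{40}\log^3a$, so $b\ge a/2$. The fourth operator $\partial_\theta-\log a$ annihilates the result. We solve these four first-order equations backwards from $\theta_0$. All exponential factors that arise are at most $1$, and therefore
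\[
|E'(\theta_A)|+|E''(\theta_A)|\ll N^{40}\log^4a .
\]

Suppose that $l\phi_P-l'\phi_{P''}$ is also small, with $P''=(a'',b'')$ nested in $P$. Then $lk'\phi_{P'}-kl'\phi_{P''}$ satisfies the last bound with $N^{42}$ in place of $N^{40}$. Its step function is integer-valued and supported in $[a/2,a]$. If $a'=a''$ or $k'/k=l'/l$, this step function changes sign at most once, so Lemma~\ref{sign} forces it to vanish.

Thus, for given $P$, at most $N$ choices of $(P',k'/k)$ occur, and their ratios are distinct. The $i$-th smallest of the heights of these ratios is $\gg\sqrt i$. Hence the number of small $E$ is
\[
\ll N^2\sum_{i\le N}N^{1+\eps}i^{-1/2}\ll N^{7/2+\eps}.
\]
These pairs therefore contribute $\lesssim N^{7/4}$ to \eqref{goal}.

\subsection*{Pairs with $a\le N^{C_0}$}
We are in the general setting of Section~4. Fix $J$ and a class. Cut $[Q,2Q)$ into intervals of length $v_0$. The pairs with $\phi_P'(\theta_J)$ in one such interval form a \emph{strand} $\rho$, and we write $Qv_\rho$ for the left endpoint. Within $O(|J|)$ of $J$ we have
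\begin{equation}\label{rigid}
\phi_P'=Qv_\rho+O(v_0)\qquad(P\in\rho).
\end{equation}
The union of the strands with $|\rho|\le\Lambda N/U$ satisfies \eqref{spread}, so Proposition~\ref{light} disposes of it. From now on all strands have $|\rho|>\Lambda N/U$. Put
\[
T=U\Lambda^{-1/2},\qquad R=\Lambda^{1/(10p)},\qquad H=R^4,\qquad\delta=R^{-1/p}.
\]

\smallskip
\textit{Step 1. Rows.}
A \emph{row} $\cR$ is the union of the strands with a given value of $\lfloor Nv_\rho\rfloor$. Put $X_\cR=\sum_{P\in\cR}\Phi(\phi_P)$. Corollary~\ref{cor}(b), with $V\ll Q/N$, and \eqref{nu} give
\[
|\E_J\,g\,(X_\cR-|\cR|)|\lesssim|\cR|^{1-1/p}(N\E_J|g|)^{1/p}+N^{-1}\qquad(|g|\le1).
\]
If $|\cR|>RN$, this shows that $\E_J|X_\cR-|\cR||\lesssim\delta|\cR|$, and we set the row aside. Otherwise take for $g$ the indicator of $\{X_\cR>R^2N\}$. By \eqref{turn} its mean is $\ll|\cR|/(R^2N)$, so
\begin{equation}\label{UI}
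\E_J(X_\cR-R^2N)_+\lesssim\delta|\cR| .
\end{equation}

Group the remaining rows into $O(N/H)$ \emph{blocks}, each made of alternate rows among $O(H)$ consecutive ones. Strands in different rows of a block satisfy
\begin{equation}\label{gap}
1/N\le|v_\rho-v_{\rho'}|\ll H/N .
\end{equation}
We shall show that a block containing $M$ pairs satisfies
\begin{equation}\label{block}
\E_J\Big|\sum_\cR X_\cR-M\Big|\lesssim R(NM)^{1/2}+\delta^{1/2}M .
\end{equation}
By Cauchy's inequality the sum over all blocks is then $\lesssim N^2(R^{-1}+\delta^{1/2})$, which gives \eqref{goal}.

\smallskip
\textit{Step 2. Rigid rotation.}
Let $W\ge0$ be a Schwartz function with $\int W=1$ and spectrum in $[-1,1]$. Choose $\theta$ uniformly in $J$ and, independently, $t$ with density $T^{-1}W(t/T)$. Write $\E$ for the joint mean. Each $v_\rho t$ is uniform modulo $1$. Put
\[
G_\rho(y)=\sum_{P\in\rho}\Phi(\phi_P(\theta)+y),\qquad\widetilde X_\cR=\sum_{\rho\subset\cR}G_\rho(v_\rho t).
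\]
By \eqref{rigid}, the difference $\phi_P(\theta+t/Q)-\phi_P(\theta)-v_\rho t$ is $\lesssim\Lambda^{-1/2}/N$ in absolute value, outside an event of negligible probability. Hence
\[
\E|X_\cR(\theta+t/Q)-\widetilde X_\cR|\lesssim\Lambda^{-1/2}|\cR| .
\]
The law of $\theta+t/Q$ is within $O(N^{-1-c})$ of that of $\theta$ in total variation, and $X_\cR\ll N|\cR|$. We may therefore replace $X_\cR$ by $\widetilde X_\cR$ in \eqref{UI} and \eqref{block}.

\smallskip
\textit{Step 3. Different rows.}
Let $\|\Psi\|_1\le1$, and suppose that the spectrum of $\Psi$ lies in a subinterval of $[-N^2,N^2]$ of length $O(N/T)$. Split $\Psi$ dyadically and apply Corollary~\ref{cor}(a). By \eqref{nu}, each piece has $\nu(K)K'\ll N/T\le\Lambda^{-1/2}|\rho|$. So
\begin{equation}\label{window}
\E_J\Big\|\sum_{P\in\rho}\big(\Psi(\phi_P+\cdot)-\widehat\Psi(0)\big)\Big\|_1\lesssim R^{-5}|\rho| .
\end{equation}

Let $\rho$ and $\rho'$ lie in different rows of the block. For any bounded real function $G$ on $\T$, Fourier expansion gives
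\[
\E_t\,G_\rho(v_\rho t)G(v_{\rho'}t)=\int_\T G(y)\Big(|\rho|+\sum_he(hy)G_{\rho,h}(y)\Big)dy,
\]
where
\[
G_{\rho,h}(y)=\sum_{k\ne0}\widehat{G_\rho}(k)\,\widehat W\big(T((k+h)v_{\rho'}-kv_\rho)\big)e(ky).
\]
As a function of $k$, the factor $\widehat W$ is the Fourier transform of a measure of total variation at most $1$, and it does not depend on $\theta$. By \eqref{gap} it is supported in an interval of length at most $2N/T$, on which $|k|\gg|h|N/H$. So the terms with $|h|>HN^\eps$ are negligible, and \eqref{window} applies to the others.

Put $D_{\rho'}=\sum_{\rho,h}|G_{\rho,h}|$, where $\rho$ runs over the strands in the other rows of the block. Then
\[
\E_J\|D_{\rho'}\|_1\lesssim HR^{-5}M=M/R .
\]
Let $G_{\rho'}^*$ equal $G_{\rho'}$ where $D_{\rho'}\le\delta M$, and zero elsewhere. By construction,
\begin{equation}\label{cross}
\E\sum_\rho G_\rho(v_\rho t)\,G^*_{\rho'}(v_{\rho'}t)\le(1+\delta)M|\rho'| .
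\end{equation}

We check that this truncation loses little. Put $\kappa(y)=\frac NT(1+\frac NT\|y\|)^{-2}$. Each $G_{\rho,h}$ has spectrum in an interval of length $2N/T$, so $D_{\rho'}\ll D_{\rho'}*\kappa$. The function
\[
u=\min\big(1,(D_{\rho'}*\kappa)/(\delta M)\big)
\]
changes by at most a bounded factor on arcs of length $T/N$. Thus $u\ll u*\mathcal F$, where $\mathcal F$ is now the Fej\'er kernel of order $\lfloor N/T\rfloor$. Applying \eqref{window} to $\Phi*\mathcal F$, we get
\begin{equation}\label{loss}
\E_J\|G_{\rho'}-G^*_{\rho'}\|_1\ll\E_J\int_\T u\,(G_{\rho'}*\mathcal F)\lesssim\frac{|\rho'|}{\delta R}+R^{-5}|\rho'|\ll\delta|\rho'| .
\end{equation}

\smallskip
\textit{Step 4. The truncated second moment.}
Put
\[
Y=\sum_\cR\min\Big(R^2N,\sum_{\rho\subset\cR}G_\rho^*(v_\rho t)\Big).
\]
Then $0\le Y\le\sum_\cR\widetilde X_\cR$, and the right side has mean $M$. By \eqref{UI} and \eqref{loss}, $M-\E Y\lesssim\delta M$. Expanding the square and using \eqref{cross} for distinct rows, we find
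\[
\E Y^2\le R^2NM+(1+\delta)M^2 .
\]
Hence $\E(Y-M)^2\lesssim R^2NM+\delta M^2$. This gives \eqref{block} and proves the first part of Theorem~\ref{thmA}.

\subsection*{Sharpness}
Let $a_1=1$, and let $a_n=4^{i^2}+n$ for $4^{i-1}<n\le4^i$. Fix $\alpha$ and $0<\theta<2$. Put $N=4^i$ and $\beta=\alpha\theta N^{i(\theta-1)}$. For $N/4<n<n+g\le N$,
\[
\alpha(a_{n+g}^\theta-a_n^\theta)=g\beta+O(N^{2-i(2-\theta)})=g\beta+o(1/N).
\]
By Dirichlet's theorem there is $1\le g\le N/4$ with $s_i:=N\|g\beta\|\le4$. So at least $N$ ordered pairs have rescaled distance $s_i+o(1)$.

Under PPC the convergence is uniform for bounded $s$, by monotonicity. Then at most $(\frac12+o(1))N$ ordered pairs have rescaled distance within $\frac18$ of $s_i$. Hence PPC fails, and Theorem~\ref{thmA} is proved.

\section{Proof for $0<\theta<1$}

\subsection*{Dense sequences, $\theta<\frac13$}
We complete the proof of Theorem~\ref{thmB}. Put $c=\frac12(\frac13-\theta_B)$. Write $u_a=\log\log a$, $w=\log\theta$ and $s=u_a-u_b$. Then
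\[
\phi_P=\alpha(e^x-e^y),\qquad y=e^{u_b+w},\quad x=e^sy .
\]
Let $G_z(s)$ be the value of $\log y$ for which $\phi_P=z$.

Choose $\chi_0\in C_c^\infty(\R)$ whose integer translates sum to $1$, and put $\kappa(z)=Nf(Nz)-\chi_0(z)$. Then $\int\kappa=0$ and $\Phi-1=\sum_j\kappa(\cdot-j)$. Let $\chi$ be a smooth cutoff supported in $[N^{-4\eps},4\eps]$ and equal to $1$ on $[N^{-3\eps},3\eps]$, so that $\chi(s)=1$ for admissible pairs. Define
\[
C_j(w)=\sum_{a,b\ge N^{1-\eps}}\chi(u_a-u_b)\,\kappa(\phi_P-j).
\]
By \eqref{first}, it is enough to prove
\begin{equation}\label{Cj}
j^2\int_\R|\widehat{C_j}(\tau)|^2d\tau\ll N^{4-\eta}\qquad(N^{\theta_A/2}\le j\le N^{1/3-c}).
\end{equation}

Parametrize the curve $\alpha(e^x-e^y)=j$ by $t=x-y$, so that $y=\log(j/\alpha)-\log(e^t-1)$. Put $r=t+s$. Differentiation gives
\[
G_j'(s)=\frac{-1}{1-e^{-r}},\qquad\frac{ds}{dt}=\frac{e^r-1}{x(e^t-1)},\qquad\frac{d^2s}{dt^2}=\frac{e^t(2\sinh r-t)}{xy(e^t-1)^2}.
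\]
On the support of $\chi$ we have $x\asymp y\asymp\log N$ and $t\asymp s\log N$. Therefore
\begin{equation}\label{curv}
z\,\partial_zG_z\gtrsim1,\qquad G_j''\gtrsim1,\qquad\frac{d^2s}{dr^2}=\Big(1+\frac{ds}{dt}\Big)^{-3}\frac{d^2s}{dt^2}\gtrsim1 .
\end{equation}
The derivatives of order $i$ of $G$ in $(s,\log z)$, and of $s$ in $r$, are $\ll_iN^{O(i\eps)}$. So the standard oscillatory integral estimates below hold uniformly, up to factors $N^{O(\eps)}$.

We have
\[
j\,\widehat{C_j}(\tau)=\sum_{a,b}e\big(\tau u_b-\tau G_j(s)\big)\,m(\tau,s),
\]
where
\[
m(\tau,s)=j\chi(s)\int\kappa(z-j)\,e\big(\tau(G_j(s)-G_z(s))\big)\,\partial_zG_z(s)\,dz .
\]
The amplitude $m$ and its derivatives in $(s,\log|\tau|)$ are $\lesssim1$, and $m$ decays rapidly beyond $|\tau|=jN^{1+O(\eps)}$. Since $\int\kappa=0$, we have $|m|\lesssim j^{-1/2}$ for $|\tau|\le j^{1/2}$. That range contributes $\lesssim N^4j^{-1/2}$ to \eqref{Cj}. It remains to treat $\tau\asymp\lambda$, smoothly localized, with $j^{1/2}\le\lambda\lesssim N^{4/3-c}$.

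Put $S(\xi)=\sum_ae(\xi u_a)$. The $u_a$ are $\gtrsim1/N$ apart. So the mean value theorem \cite{MV} gives
\begin{equation}\label{MV}
\int_I|S|^2\lesssim N(N+|I|)
\end{equation}
for every interval $I$. Fourier inversion in $s$ and stationary phase now yield
\[
j\,\widehat{C_j}(\tau)=\lambda^{-1/2}\int S(\xi)\overline{S(\xi')}\,m_1(\xi,\xi')\,e(\Omega(\xi,\xi'))\,d\xi+O\big(N^{1+O(\eps)}(N+\lambda)\lambda^{-3/2}\big).
\]
Here $\xi'=\xi-\tau$, the smooth amplitude $m_1$ is supported where $\xi,\xi'=\lambda N^{O(\eps)}$, and $\Omega$ is the critical value of $-\tau G_j(s)-\xi s$. The error term is acceptable in \eqref{Cj}. At the critical point $r=\log(\xi/\xi')$, and $(\partial_\xi+\partial_{\xi'})\Omega=-s(r)$.

Square the main term and integrate in $\tau$. With $S_\zeta(\xi)=S(\xi+\zeta)\overline{S(\xi)}$, we obtain $\lambda^{-1}\int\mathcal I(\zeta)\,d\zeta$ over $|\zeta|\lesssim\lambda$. Here $\mathcal I(\zeta)$ is a bilinear form in $S_\zeta(\xi)$ and $\overline{S_\zeta(\xi')}$, with phase $\Omega(\xi+\zeta,\xi'+\zeta)-\Omega(\xi,\xi')$.

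Since $-\partial_\xi\partial_{\xi'}s(r)=s''(r)/(\xi\xi')$, the mixed derivative of this phase has size $\gtrsim|\zeta|\lambda^{-2}$, by \eqref{curv}. H\"ormander's $L^2$ estimate for phases with non-vanishing mixed derivative \cite[Chapter~IX, \S1]{St} gives
\[
|\mathcal I(\zeta)|\lesssim\lambda|\zeta|^{-1/2}\int_{|\xi|\lesssim\lambda}|S_\zeta|^2d\xi .
\]
We use this for $|\zeta|>Z_0=\min(\lambda,N)^{2/3}$. For smaller $\zeta$ we use the trivial bound $|\mathcal I(\zeta)|\lesssim N^2(N+\lambda)^2$. By \eqref{MV}, the total is
\[
\lesssim\frac{Z_0}\lambda N^2(N+\lambda)^2+\max_{Z_0\le Z\lesssim\lambda}\frac{N^2(N+\lambda)(N+Z)}{Z^{1/2}}
\lesssim N^4\lambda^{-1/3}+N^{8/3}\lambda+N^2\lambda^{3/2}.
\]
This proves \eqref{Cj}, and with it Theorem~\ref{thmB}.

\subsection*{Rational sets}
We prove Theorem~\ref{thmC}. By Theorem~\ref{thmB} we may take $\Theta\subset(0,1)$. Fix $\delta>0$, a residue class $r$ modulo $q$, and any set $\mathcal B$ of positive integers. We claim that \eqref{goal} holds for the sum over integers $a\ne b$ in $(\delta N,N]$ with $a\equiv r\pmod q$ and $b\in\mathcal B$.

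Put $c=(1-\theta_B)/10$, and divide $\Theta$ into intervals $J$ with $\frac12N^{-c}\le|J|\le N^{-c}$. Write
\[
y=y_{b,j}(\theta)=(b^\theta+j/\alpha)^{1/\theta},\qquad I_b=(\delta N,N]\setminus[b-N^{1-\eps},b+N^{1-\eps}].
\]
Let $\cP$ consist of the $(b,j)$ with $y_{b,j}(\theta_J)\in I_b$. On $J$ each $y$ moves by $O(N^{1-c}\log N)$. Apply \eqref{first} to the pairs for which $a$ is close to $b$ or to an endpoint of $I_b$. It shows that we may replace the sum of the $\Phi(\phi_P)$ by
\[
\sum_{(b,j)\in\cP}\ \sum_{a\equiv r}Nf\big(N\alpha(a^\theta-y^\theta)\big).
\]

Let $K_0\asymp N^\theta$ be the value of $N\alpha\theta y^{\theta-1}$ at $\theta_J$, rounded to a power of $1+N^{-c}$. Replacing the argument of $f$ by $K_0(a-y)$ costs $\lesssim N^{2-c}$ in the mean. The inner sum becomes
\[
\frac N{qK_0}\sum_k\widehat f\Big(\frac k{qK_0}\Big)e\Big(\frac{k(y-r)}q\Big).
\]
Since $N/K_0$ approximates $\partial y/\partial j$, the terms $k=0$ form a Riemann sum. They give the main term $\sum_b|I_b|/q$ with a power saving.

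For the other terms, split $\cP$ into $\lesssim N^c$ classes according to $K_0$, the sign of $j$, and the dyadic size of $|y'|$. We apply Corollary~\ref{cor}(b) to the functions $(y-r)/q$ in each class. We show below that its hypotheses hold and that $\nu(K)\lesssim N^{6c}$. As $|\cP|\ll N^{1+\theta}$ and $K\lesssim N^\theta$, H\"older's inequality bounds the total by
\[
\lesssim N^{1-\theta}\,(N^{1+\theta})^{1-1/p}\,(N^{7c+2\theta})^{1/p}\ll N^{2-3c/p},
\]
which proves the claim.

Put $L=\log b$, $u=1-(b/y)^\theta$ and $\beta=1/\theta-1>0$. Then $u$ stays in a compact subset of $(-\infty,1)$, $|u|\gtrsim1$, and
\[
u'=-Lu(1-u),\qquad y'=-\frac{yu}\theta\Big(L-\frac{\log(1-u)}{\theta u}\Big).
\]
Thus $F=\log|y'|$ satisfies
\[
F=L+\log L+\log|u|+h_0,\quad F'=-L(1+\beta u)+h_1,\quad F''=\beta L^2u(1-u)+Lh_2,
\]
where the $h_i$ are smooth functions of $(\theta,u,1/L)$. In particular $|y'|=N^{1+O(\eps)}$ and $y''\ll|y'|\log N$, as required.

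Consider two functions counted together in $\nu(K)$, and let $\Delta$ denote differences at $\theta_J$. Markov's inequality for their Taylor polynomials shows that $\Delta F$, $\Delta F'$ and $\Delta F''$ are $O(\sigma)$, where $\sigma\lesssim N^{3c-1}$. The first formula gives $u_1\asymp u_2$ and $\Delta L\ll\sigma+|\Delta u/u|$. The second gives $L\Delta u\ll\sigma+|\Delta L|$. So $\Delta u\ll\sigma$ if $|u|\ge L^{-1/2}$.

If $|u|<L^{-1/2}$, the second formula gives $\Delta L\ll\sigma+L|\Delta u|$, and the third gives $L^2\Delta u\ll\sigma+L^{1/2}|\Delta L|$. Again $\Delta u\ll\sigma$. In both cases $|\Delta L|\lesssim\sigma$. Hence $b$ and $j$ each take $\lesssim N^{3c}$ values, and $\nu(K)\lesssim N^{6c}$.

We now remove $\delta$. For almost every $\theta$, the claim shows that each block $(Y/2,Y]$ contains $O_\theta(Y)$ pairs with $\|\alpha(a^\theta-b^\theta)\|\le1/Y$. Divide $\T$ into $N$ equal arcs, and count the points $\alpha a^\theta$ with $a\le Y$ in each arc. For $Y\le N$, Minkowski's inequality bounds the $\ell^2$ norm of these counts by $O_\theta(Y^{1/2})$. So only $O_{\theta,s}(\delta^{1/2}N)$ pairs at distance at most $s/N$ have a member below $\delta N$.

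Let $\mathcal N(\mathcal A',\mathcal B)$ count the pairs in $\mathcal A'\times\mathcal B$ with $a\ne b$, $a,b\le N$ and $\|\alpha(a^\theta-b^\theta)\|\le s/N$. We have shown that, for periodic $\mathcal A'$ and arbitrary $\mathcal B$, almost every $\theta\in(0,1)$ satisfies
\[
\mathcal N(\mathcal A',\mathcal B)=\frac{2s}N\,|\mathcal A'\cap[1,N]|\,|\mathcal B\cap[1,N]|+o(N)\qquad(s>0).
\]
Let $\mathcal A$ be rational of density $\varrho>0$, and let $\mathcal A'$ run through a sequence of periodic approximations. Since
\[
|\mathcal N(\mathcal A,\mathcal A)-\mathcal N(\mathcal A',\mathcal A)|\le\mathcal N(\mathbb N,\mathcal A\triangle\mathcal A'),
\]
we get $\mathcal N(\mathcal A,\mathcal A)\sim2s\varrho^2N$. After rescaling, this is PPC, and Theorem~\ref{thmC} follows.

\section{The decoupling estimate}

\begin{proof}[Proof of Proposition~\ref{dec}]
By Bernstein's inequality, the first derivatives of $A(\theta,\cdot,\cdot)$ are $N^{O(1)}$. For $d=d(c,C)$ large, we may therefore replace each $\phi_P$ by its Taylor polynomial of degree $d$ on $J$, at a total cost $O(N^{-1})$. Put $p=d(d+1)$ and $\delta=\ell/|J|$.

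Let $\mathcal V$ be the group of real polynomials of degree at most $d$, modulo integer constants. Each interval $I$ gives coordinates $(c_0,\dots,c_d)\in\T\times\R^d$ on $\mathcal V$, through
\[
\phi=\sum_rc_r\tau_I^r,\qquad\tau_I=(\theta-\theta_I)/|I|.
\]
We use Lebesgue measure in the coordinates of $J$. When $|I|=\ell$, this is $\delta^{-p/2}$ times Lebesgue measure in the coordinates of $I$. Frequencies are linear functionals $\xi$ on polynomials with $\xi(1)\in\Z$.

\smallskip
\textit{Step 1. Localization.}
By (i), the vectors $(c_1,\dots,c_d)$ of the $\phi_P$, in the coordinates of $I$, lie in $Z$ balls of radius $O(1/K)$. Take the indicator of the $N^{\eps/2}/K$-neighbourhood of these vectors. Convolve it with $K^d\psi(K\cdot)$, where $\psi$ is a Schwartz function of integral $1$ with spectrum in the unit ball. Call the result $\chi_I$.

The function $\chi_I$ is bounded. Up to negligible errors it equals $1$ at every $\phi_P$, and its mass outside the doubled neighbourhood is negligible. Put
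\[
F_I(\phi)=\chi_I(\phi)\,\E_IA(\theta,\phi(\theta),\phi'(\theta)),\qquad F=\delta\sum_IF_I .
\]
We must bound $\sum_P|F(\phi_P)|$. By (ii), up to a negligible error,
\begin{equation}\label{FI}
\|F_I\|_p^p\lesssim\delta^{-p/2}ZK^{-d}B_I .
\end{equation}
The frequencies coming from $A$ are the functionals $\phi\mapsto k\phi(\theta)+s\phi'(\theta)$ with $\theta\in I$, $k\in\mathcal K$ and $|s|\le K\ell$. Hence the spectrum of $F_I$ satisfies
\begin{equation}\label{spec}
\xi(1)\in\mathcal K,\qquad\xi(\tau_I^r)\ll K\quad(1\le r\le d).
\end{equation}
The same then holds for every interval containing $I$, with a uniform constant.

\smallskip
\textit{Step 2. Decoupling.}
We claim that
\begin{equation}\label{cone}
\Big\|\sum_IF_I\Big\|_p\lesssim\Big(\sum_I\|F_I\|_p^2\Big)^{1/2}.
\end{equation}
This is the known conical form of Lemma~\ref{BDG}. We recall its derivation, which follows Pramanik and Seeger~\cite{PS}. At the cost of a factor $N^\eps$, a smooth partition of unity lets us assume that $\xi(1)=k_0+O(KN^{-\eps})$ for a fixed $k_0\asymp K$.

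Group the intervals into a tree in which a child has relative length $\sigma\asymp N^{-\eps/d}$. The tree has $O_\eps(1)$ levels. In the coordinate $\tau$ of a parent, the spectrum attached to a child $[\tau_0,\tau_0+\sigma]$ satisfies $\xi((\tau-\tau_0)^r)\ll K\sigma^r$. Replacing $\xi(1)$ by $k_0$ changes the left side by $O(K\sigma^d)$.

So the vector $(\xi(\tau),\dots,\xi(\tau^d))/k_0$ lies in a set as in Lemma~\ref{BDG}. Apply that lemma for each fixed $c_0$, and integrate over $c_0$ using Minkowski's inequality. Iterating down the tree gives \eqref{cone}.

\smallskip
\textit{Step 3. Sampling.}
By \eqref{cone}, H\"older's inequality and \eqref{FI}, we have $\|F\|_p^p\lesssim ZK^{-d}B$, up to a negligible error. By \eqref{spec}, the spectrum of $F$ lies in a box of size $O(K')\times O(K)^d$ in the coordinates of $J$. Every box of the dual size contains $O(\nu(K))$ of the $\phi_P$. Writing $F$ as its convolution with a reproducing kernel, we get
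\[
\sum_P|F(\phi_P)|^p\ll\nu(K)K'K^d\|F\|_p^p\lesssim\nu(K)K'ZB,
\]
again up to a negligible error. H\"older's inequality completes the proof.
\end{proof}

\section{The estimate for uniform motion}

\begin{proof}[Proof of Proposition~\ref{lin}]
Here ``negligible'' refers to powers of $K$. Put $Y=U^{1/2}$, so that $T=Y^3$. Let $H=U^{2c_0}$ with $c_0$ small. Divide $[1,3]$ into $O(K/H)$ intervals $[v_*,v_*+H/K)$. Each carries $O(\mu KH)$ points. Fix one of them, and fix a non-negative $W\in C_c^\infty(\R)$ with $W\ge1$ on $[0,1]$. By Cauchy's inequality it suffices to prove
\begin{equation}\label{L2}
\frac1T\int W(t/T)\Big|\sum_P\Psi(x_P+v_Pt)\Big|^2dt\ll\mu^2K^2H .
\end{equation}

Expand the square, with frequencies $k$ and $k+h$, and apply Poisson summation in $k$. Put $\Delta=K(v_P-v_{P'})$ and $\xi=K(x_P-x_{P'})$, choosing the representative with $|\xi|\le K/2$. Up to a negligible error, the left side of \eqref{L2} is $\sum_h\sum_{P,P'}I_h$, where
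\[
I_h=Ke(-hx_{P'})\int\beta_h(s)e(s\xi)\widehat W\big(T(hv_{P'}-s\Delta)\big)ds,\qquad\beta_h(s)=\beta(s)\overline{\beta(s+h/K)}.
\]
Integration by parts shows that $I_h$ is negligible unless $|\xi|\le TH^2$.

\smallskip
\textit{The terms $h=0$.}
These are negligible unless $|\Delta|\le H/T$, and then unless $|\xi|\le H^2$. This leaves $O(\mu)$ choices of $P'$ for each $P$. Since $I_0\ll K$, the total is $O(\mu^2K^2H)$.

\smallskip
\textit{The terms $h\ne0$.}
These are negligible unless $|\Delta|\asymp|h|$, so $h\ll H$. Substitute $s=(hv_{P'}-u/T)/\Delta$. For $|\Delta|\gg1$ and $\xi\ll TH^2$ we find
\[
I_h=\frac K{T|\Delta|}\,e\Big(\frac{hv_*\xi}\Delta-hx_{P'}\Big)\Big(\beta_h\Big(\frac{hv_*}\Delta\Big)W\Big(\frac{-\xi}{T\Delta}\Big)+O(T^{-1})\Big).
\]

From now on, $\preccurlyeq$ hides factors $H^{O(1)}$ with absolute exponents, and in particular logarithms. Place the points $(Kx_{P'},Kv_{P'})$ in $O(KH/Y)$ cells of size $Y^2\times Y^{-1}$. Fix a cell and move its corner to the origin. Its $O(\mu Y)$ points have coordinates $(\xi_i,\sigma_i)$. Any interval of length $Y^{-2}$ contains $O(\mu)$ of the $\sigma_i$.

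The relevant points $P$ have coordinates $z=(\xi,\sigma)$ in a region $\mathcal D$ where $\xi\ll Y^3H^2$ and $1\ll|\sigma|\ll H$. There are $\preccurlyeq\mu Y^3$ of them. As $P'$ runs over the cell, the amplitude of $TI_h/K$ varies by $\preccurlyeq1/Y$. So the cell contributes
\begin{equation}\label{cell}
\preccurlyeq\frac K{Y^3}\sum_z\big(|S(z)|+\mu\big),\qquad S(\xi,\sigma)=\sum_iw_i\,e\Big(hv_*\frac{\xi-\xi_i}{\sigma-\sigma_i}\Big),
\end{equation}
where the $w_i$ have modulus $1$ and do not depend on $z$.

We estimate the fourth moment of $S$ over $\mathcal D$. Integrate in $\xi$ against a majorant with spectrum in $[-Y^{-3},Y^{-3}]$. A quadruple of points survives only if
\[
\Big|\frac1{\sigma-\sigma_1}+\frac1{\sigma-\sigma_2}-\frac1{\sigma-\sigma_3}-\frac1{\sigma-\sigma_4}\Big|\le Y^{-3}.
\]
Put $p_r=\sigma_1^r+\sigma_2^r-\sigma_3^r-\sigma_4^r$. As $\sigma_i\ll1/Y$, the condition implies $|p_1+p_2/\sigma|\preccurlyeq Y^{-3}$. Hence $|p_1|\preccurlyeq Y^{-2}$, and three points leave $\preccurlyeq\mu$ choices for the fourth. It also follows that
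\[
|p_2+2(\sigma_1-\sigma_3)(\sigma_2-\sigma_3)|\preccurlyeq Y^{-3}.
\]
So the surviving $\sigma$ have measure $\preccurlyeq\min\big(1,Y^{-3}|(\sigma_1-\sigma_3)(\sigma_2-\sigma_3)|^{-1}\big)$. Therefore
\[
\iint_{\mathcal D}|S|^4\preccurlyeq Y^3\cdot\mu^4Y\sum_{1\le i,j\ll Y}\min\Big(1,\frac Y{ij}\Big)\preccurlyeq\mu^4Y^5 .
\]

After the common phase $hv_*\xi/\sigma$ is removed, the phases in $S$ have $\xi$-derivative $\preccurlyeq Y^{-1}$ and $\sigma$-derivative $\preccurlyeq Y^2$. Thus $|S|$ varies by $\preccurlyeq\mu Y^{5/6}$ on the rectangle of size $Y^{5/6}\times Y^{-13/6}$ around each $z$. These rectangles have area $Y^{-4/3}$ and overlap $O(\mu)$ times. By H\"older's inequality,
\[
\sum_z|S(z)|\preccurlyeq\mu^2Y^{23/6}+(\mu Y^3)^{3/4}\big(\mu Y^{4/3}\cdot\mu^4Y^5\big)^{1/4}\ll\mu^2Y^{23/6}.
\]
Insert this in \eqref{cell}, and sum over the cells and over $h$. The terms $h\ne0$ contribute $\preccurlyeq\mu^2K^2Y^{-1/6}$. For sufficiently small $c_0$ this proves \eqref{L2}.
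\end{proof}

\end{document}
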